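\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\eps}{\epsilon}
\newcommand{\id}{\mathrm{id}}

\begin{document}
\title[Pesin theory with non-H\"older derivatives]{Validity vs.\ failure of Pesin theory with non-H\"older derivatives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct an area-preserving $C^1$ diffeomorphism of the two-torus that has non-zero Lyapunov exponents almost everywhere and is topologically conjugate to a minimal translation. Pesin's entropy formula is therefore false in class $C^1$. The derivative can be given any modulus of continuity for which an explicit series converges. When the series diverges, we show that every hyperbolic measure comes with periodic orbits, so that no such example exists.
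\end{abstract}
\maketitle

\section{Introduction}

We consider a diffeomorphism $f$ of a closed Riemannian manifold $M$, with an invariant probability measure $\mu$. The Lyapunov exponents $\lambda_1\ge\dots\ge\lambda_d$, defined $\mu$-almost everywhere, are the exponential rates at which $Df^n$ stretches tangent vectors. An ergodic measure is \emph{hyperbolic} if none of its exponents is zero.

When $Df$ is H\"older continuous, the exponents govern the behavior of actual orbits. Pesin \cite{Pe} (see also Ma\~n\'e \cite{Ma}) proved that if $\mu$ is the normalized volume, then its entropy is
\begin{equation}\label{pesin}
h_\mu(f)=\int\sum_i\max(\lambda_i,0)\,d\mu .
\end{equation}
Katok \cite{K80} proved that for every hyperbolic measure,
\begin{equation}\label{katok}
\operatorname{supp}\mu\subset\overline{\{\text{hyperbolic periodic points of }f\}} .
\end{equation}

Both statements make sense for $C^1$ maps, and one would like to know how much regularity they require. The inequality $\le$ in \eqref{pesin} always holds, by Ruelle \cite{Ru}. Equality holds for $C^1$-generic conservative diffeomorphisms, by Tahzibi \cite{Ta} on surfaces and by Sun and Tian \cite{ST} in general. It also holds in the presence of a suitable dominated splitting \cite{ST,CCE}.

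In the opposite direction, Pugh \cite{Pu} showed that the stable manifold theorem of Pesin theory fails in class $C^1$. Bonatti, Crovisier and Shinohara \cite{BCS} then found hyperbolic measures whose points have neither stable nor unstable manifolds. These examples do not concern the volume, and so they say nothing about \eqref{pesin}. To our knowledge, it has remained open whether \eqref{pesin} holds for every conservative $C^1$ diffeomorphism, and the regularity needed for \eqref{katok} was not known.

In this paper we show that \eqref{pesin} fails, even for derivatives that are very nearly H\"older, and we determine the moduli of continuity for which \eqref{katok} holds. The precise statements are at the end of Section \ref{s:model}.

A similar structure appears in the theory of chains with complete connections. In the model of Berger, Hoffman and Sidoravicius \cite{BHS}, as analysed by Dias and Friedli \cite{DF}, time is cut into nested blocks. A sign is handed from each scale to the one below by a coupling that involves only the beginnings of the blocks. The strength of the coupling tends to zero with the scale, which makes the transition rule continuous. Each handover has a price, and it is shown in \cite{DF} that a series of these prices separates survival of the sign from loss of memory. Our construction resembles this scheme, with the expanding direction of the derivative in the role of the sign.

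Several ingredients are borrowed. The maps are built by the conjugation method of Anosov and Katok \cite{AK}. Small rotations in tiny regions were used by Ma\~n\'e and Bochi \cite{Bo} to destroy exponents; we use them to preserve exponents. Averaging over a rotation to bound an exponent from below goes back to Herman \cite{He}, see also \cite{AB}. Multiscale control of the angles between successive hyperbolic matrices appears in \cite{Yo,WY}. Our proof of \eqref{katok} is Katok's closing argument, applied at a carefully chosen scale. For other work in low regularity, see \cite{ACW} on generic conservative maps, \cite{Ko,BMOS} on $C^1$ Anosov maps, and \cite{Bou,DGT} on SRB measures under a Dini condition.

\subsection{Maps considered}
A \emph{modulus} is a non-decreasing function $\omega$, tending to $0$ at $0$, of the form
\[
\omega(e^{-s})=e^{-s\delta(s)}\quad(s\ge1),\qquad\text{with }\delta:[1,\infty)\to(0,1]\text{ non-increasing}.
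\]
We take $\omega$ constant on $[e^{-1},\infty)$. The number $\delta(s)$ is the H\"older exponent seen at distance $e^{-s}$. Observe that $\omega(r)\ge r$ for small $r$, and that $\omega(r)/r$ is non-increasing. A diffeomorphism is \emph{of class $C^{1,\omega}$} if, in charts, $\|Df(z)-Df(z')\|\le C\omega(|z-z'|)$ for some $C$.

The relevant quantity is the sum of these exponents along a tower of exponentials:
\[
\Sigma(\omega):=\sum_{n\ge0}\delta(T_n),\qquad T_0:=1,\quad T_{n+1}:=e^{T_n}.
\]

\subsection{Passing a direction from one scale to the next}
Suppose that a map stretches during $\ell$ steps and then undoes this exactly during the next $\ell$ steps. Call each of the two halves a \emph{block}. The map is periodic, and the direction expanded by one block is contracted by the next.

This cancellation is fragile. If tangent vectors are turned by a tiny angle $\eps$ at the beginning of each block, the stretchings add up, except for a loss of about $\log(1/\eps)$ per block. We turn them inside tiny squares, so that points hardly move. After a large number of blocks, we undo all the turns in reverse order. The result is again periodic, with much longer blocks, and the procedure can be repeated.

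Throughout, $R_\alpha(z):=z+\alpha$ on $\T^2=\R^2/\Z^2$. Matrix norms are operator norms, and norms of matrix-valued functions are suprema. All $2\times2$ matrices in the construction have determinant $1$, so that $\|X^{-1}\|=\|X\|\ge1$.

\section{The multiscale model}\label{s:model}

The first scale uses the following theorem of Katok \cite{K79}. \emph{There is a $C^\infty$ area-preserving diffeomorphism $\Phi$ of the closed disk, tangent to the identity to infinite order on the boundary, with non-zero Lyapunov exponents almost everywhere.} Fix $\Phi$, a number $K\ge\max(2,\|D\Phi\|)$, and $\Lambda:=30\log(2K)\ge40$.

If $Q\ge2$ is a power of $2$, let $\tilde Q$ be the power of $3$ in $[Q,3Q)$. The \emph{$Q$-grid} is the image of $Q^{-1}\Z\times\tilde Q^{-1}\Z$ in $\T^2$. It is a cyclic group of even order $Q\tilde Q$, and every point of $\T^2$ is within distance $2/Q$ of one of its generators.

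Let $Q_1$ be a large power of $2$, and $\alpha_1$ a generator of the $Q_1$-grid. Given $Q_k$ and $\alpha_k$, put
\[
q_k=2\ell_k:=Q_k\tilde Q_k .
\]
Let $Q_{k+1}$ be the power of $2$ in $[e^{\Lambda q_k},2e^{\Lambda q_k})$, and let $\alpha_{k+1}$ be a generator of the $Q_{k+1}$-grid with
\begin{equation}\label{alpha}
|\alpha_{k+1}-\alpha_k|\le2/Q_{k+1}.
\end{equation}

Let $\cC_k$ be the closed rectangle centered at $0$ with sides $1/Q_k$ and $1/\tilde Q_k$, and let $c^k_t:=t\alpha_k$. The \emph{$k$-cells} $c^k_t+\cC_k$, for $-\ell_k<t\le\ell_k$, tile the torus. The two cells
\[
\cC_k\qquad\text{and}\qquad\cC_k^*:=c^k_{\ell_k}+\cC_k
\]
are the \emph{$k$-folds}. Each is invariant under $z\mapsto-z$. A \emph{$k$-block} is the passage from one $k$-fold to the other, which takes $\ell_k$ steps of $R_{\alpha_k}$.

At each scale we shall choose \emph{twists} $\gamma^k_1,\dots,\gamma^k_{\ell_k}$. These are smooth area-preserving diffeomorphisms of $\cC_k$ that are odd and equal to the identity near the boundary. We then set
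\[
\Gamma^k_t:=\gamma^k_t\circ\dots\circ\gamma^k_1,\qquad\Gamma^k_0:=\id,\qquad h_k(c^k_t+u):=c^k_t+\Gamma^k_{|t|}(u)\quad(u\in\cC_k),
\]
and, with $H_0:=\id$,
\[
H_k:=H_{k-1}\circ h_k,\qquad f_k:=H_k\circ R_{\alpha_k}\circ H_k^{-1}.
\]
All these maps are smooth and preserve area. The maps $h_k$ and $H_k$ are odd, so that
\begin{equation}\label{even}
DH_k(-z)=DH_k(z).
\end{equation}

\subsection{The definition of the twists}\label{s:twists}
At the first scale, all the $\gamma^1_t$ are equal to the same map. It is a homothetic copy of $\Phi$ on the disk of radius $1/(20Q_1)$ centered at $(1/(4Q_1),0)$, it is extended to the opposite disk by oddness, and it is the identity elsewhere.

Assume now that $H_k$ has been defined. The strength of the next perturbation is
\[
\eps_k:=q_k^{-3}\,\omega(Q_{k+1}^{-4}).
\]
Let $\square:=[-\frac12,\frac12]^2$. Choose a smooth even function $\zeta$, equal to $1$ on $(1-2/q_k)\square$ and to $0$ outside $(1-1/q_k)\square$, with derivatives of order $j\le3$ bounded by $Cq_k^j$. Let $\phi^\xi$ be the Hamiltonian flow of $\frac12|w|^2\zeta(w)$, oriented so that near $0$ it is the rotation $\mathrm{Rot}_\xi$ by the angle $\xi$.

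A time $t\in\{1,\dots,\ell_{k+1}\}$ is a \emph{beginning} if $c^{k+1}_t$ lies in a $k$-fold. If $t$ is not a beginning, we put $\gamma^{k+1}_t:=\id$. If it is, we put
\[
L_t:=DH_k(c^{k+1}_t)
\]
and choose an angle $\xi^{k+1}_t\in[0,\eps_k]$. Consider the squares $Q_{k+1}^{-2}(j+\square)$, $j\in\Z^2$, that are contained in the parallelogram $L_t\cC_{k+1}$. Let $\tau_t$ act on each of them as the homothetic copy of $\phi^{\xi^{k+1}_t}$, and as the identity elsewhere. Then
\[
\gamma^{k+1}_t:=L_t^{-1}\circ\tau_t\circ L_t
\]
is odd and equal to the identity near the boundary of $\cC_{k+1}$. The collection of angles $(\xi^k_t)$ is called the \emph{environment}.

\subsection{Failure of the entropy formula for a convergent series}
For a suitable environment, the maps $f_k$ converge to the example in our first result.

\begin{theorem}\label{t1}
Let $\omega$ be a modulus with $\Sigma(\omega)<\infty$. There is an area-preserving diffeomorphism $f$ of $\T^2$, of class $C^{1,\omega}$, with the following properties.
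\begin{enumerate}
\item $f=H\circ R_\alpha\circ H^{-1}$, where $H$ is an area-preserving homeomorphism and $R_\alpha$ is minimal.
\item The Lyapunov exponents of $f$ are $\pm\lambda$ at Lebesgue-almost every point, for some $\lambda>0$.
\end{enumerate}
\end{theorem}

Such a map is uniquely ergodic and has zero topological entropy. It has no periodic point, and no two distinct orbits are asymptotic. Taking its product with the identity of $\T^{d-2}$ gives the following.

\begin{corollary}
If $\Sigma(\omega)<\infty$, then \eqref{pesin} fails for some volume-preserving $C^{1,\omega}$ diffeomorphism of $\T^d$, for every $d\ge2$. In particular it fails in class $C^1$.
\end{corollary}

\begin{remark}
The series converges for $\delta(s)=1/\log\log(s+20)$, which gives essentially
\[
\omega(r)=r^{1/\log\log\log(1/r)}.
\]
Hence the Dini condition does not imply \eqref{pesin}, and neither does a modulus $\exp(-|\log r|^\beta)$ with $\beta<1$.
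\end{remark}

\subsection{Periodic orbits for a divergent series}
The next result holds in every dimension, and for all hyperbolic measures.

\begin{theorem}\label{t2}
Let $\omega$ be a modulus with $\Sigma(\omega)=\infty$. Then \eqref{katok} holds for every $C^{1,\omega}$ diffeomorphism of a closed manifold and each of its hyperbolic measures.
\end{theorem}

Constant functions $\delta$ give the H\"older case. The theorem also covers moduli that are not H\"older: take $\delta(T_n)=1/(n+1)$, with $1/\delta$ affine in $\log s$ in between. Together, the two theorems identify the threshold.

\begin{corollary}
For a modulus $\omega$, the following are equivalent.
\begin{enumerate}
\item $\Sigma(\omega)=\infty$.
\item Katok's statement \eqref{katok} holds throughout the class $C^{1,\omega}$.
\item Every area-preserving $C^{1,\omega}$ diffeomorphism of $\T^2$ without periodic points has zero exponents almost everywhere.
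\end{enumerate}
\end{corollary}

Indeed, Theorem \ref{t2} gives (1)$\Rightarrow$(2), the ergodic decomposition gives (2)$\Rightarrow$(3), and Theorem \ref{t1} gives (3)$\Rightarrow$(1).

Section \ref{s:blocks} collects the properties of the blocks. Theorem \ref{t1} is proved in Section \ref{s:t1}, and Theorem \ref{t2} in Section \ref{s:t2}. The two appendices contain the derivative estimates and a closing lemma.

\section{The environment and the blocks}\label{s:blocks}

In Sections \ref{s:blocks} and \ref{s:t1} and in Appendix \ref{a:mod}, we assume that $\Sigma(\omega)<\infty$, so that $\delta(s)\to0$. The letter $C$ denotes constants that do not depend on $k$, on $Q_1$ or on the environment, and $Q_1$ is large in terms of these constants and of $\omega$.

When $k$ is fixed, we drop it and mark objects of scale $k+1$ with a prime. Thus $q=q_k$, $\eps=\eps_k$, $Q'=Q_{k+1}$, $c'_t=c^{k+1}_t$, and so on. We put
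\[
B_k:=\max(\|DH_k\|,\|D^2H_k\|),\qquad B:=B_k .
\]

\subsection{The distortion}
The following bounds are proved in Appendix \ref{a:mod}.

\begin{proposition}\label{p:reg}
In every environment and for all $k\ge1$:
\begin{enumerate}
\item $\|Df_k\|\le2K$ and $\|D^2f_k\|\le Q_k^3$;
\item $B_k\le Q_{k+1}^{1/10}$;
\item the function $\Delta_k:=Df_{k+1}-Df_k$ satisfies
\[
\|\Delta_k\|\le C/q_k,\qquad\|\Delta_k(z)-\Delta_k(z')\|\le C\omega(|z-z'|)/q_k .
\]
\end{enumerate}
\end{proposition}

In particular,
\begin{equation}\label{sizes}
\log B_{k-1}\le\log q,\qquad\log B\le Cq,\qquad Q\le q\le(Q')^{1/40}.
\end{equation}

The \emph{growth rate} of the $k$-blocks is
\[
a_k:=\frac1{\ell_k}\cdot q_k\int_{\cC_k}\log\|D\Gamma^k_{\ell_k}(u)\|\,du ,
\]
where $q_k\int_{\cC_k}$ is the average over $\cC_k$. Since $h_k$ is the identity on $\cC_k$ and acts by $\Gamma^k_{\ell_k}$ on $\cC_k^*$, we have for $u\in\cC_k$
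\begin{equation}\label{folds}
\|DH_k(u)\|\le B_{k-1},\qquad\|DH_k(c_\ell+u)\|\ge\|D\Gamma_\ell(u)\|/B_{k-1}.
\end{equation}

\subsection{The beginnings}
Let $t_1<\dots<t_p$ be the beginnings in $\{1,\dots,\ell'\}$, and let
\[
M_i:=L_{t_{i+1}}L_{t_i}^{-1}\qquad(1\le i<p).
\]
Most of these matrices are, up to a small displacement, derivatives of $f_k$ over a complete $k$-block. This gives the following estimate.

\begin{lemma}\label{l:begin}
We have $p\le4q'/q$, and
\[
\sum_{i<p}\log\|M_i\|\ge\frac{q'}q\,(\ell a_k-C\log q).
\]
\end{lemma}

\begin{proof}
A $k$-cell contains at most $2q'/q$ points of the $Q'$-grid. This bounds $p$.

Let $\psi:=\log\|DH_k\|$. This function is even and $B$-Lipschitz, and $0\le\psi\le\log B$. By \eqref{folds}, its average over $\cC_k^*$ is at least $\ell a_k-\log q$.

Call $t\in(-\ell',\ell']$ \emph{central} if $c'_t$ lies in $\cC_k^*$ at distance more than $2q/Q'$ from the boundary. The $(k+1)$-cells centered at these points cover $\cC^*_k$, except for part of a boundary layer of width $3q/Q'$, whose relative area is at most $Cq^2/Q'$. These cells have diameter at most $2/Q'$. Comparing the sum with the integral, we get
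\begin{equation}\label{riemann}
\sum_{t\text{ central}}\psi(c'_t)\ge\frac{q'}q\Bigl(\ell a_k-\log q-\frac{Cq^2\log B+CB}{Q'}\Bigr)\ge\frac{q'}q(\ell a_k-2\log q).
\end{equation}

Let $t$ be central and $|s|\le\ell$. By \eqref{alpha}, $c'_{t+s}$ is within $q/Q'$ of $c'_t+s\alpha_k$, so it lies in the interior of the $k$-cell centered at $c_{\ell+s}$. Hence, if $\ell<t\le\ell'-\ell$, then $t=t_i$ for some $i$, we have $t_{i\pm1}=t\pm\ell$, and both points $c'_{t\pm\ell}$ lie in $\cC_k$. By \eqref{folds},
\[
\log\|M_{i-1}\|+\log\|M_i\|\ge2\psi(c'_t)-2\log q .
\]
Different central times involve different indices $i-1,i$, and all the numbers $\log\|M_i\|$ are non-negative. Therefore
\[
\sum_{i<p}\log\|M_i\|\ge2\sum_{\substack{t\text{ central}\\ \ell<t\le\ell'-\ell}}\psi(c'_t)-\frac{4q'}q\log q .
\]
The set of central times and the values $\psi(c'_t)$ are invariant under $t\mapsto-t$. Twice the last sum thus differs from the left side of \eqref{riemann} by at most $Cq\log B\le q'/q$. The lemma follows.
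\end{proof}

\subsection{The random angles}
For a beginning $t$, the \emph{core} of $\tau_t$ is obtained by shrinking each of its squares about the center by the factor $1-4/q$.

\begin{lemma}\label{l:twist}
For every choice of the angle,
\[
\|D\tau_t^{\pm1}-I\|\le C\eps q^2,\qquad\|D^2\tau_t^{\pm1}\|\le C(Q')^2,\qquad|\tau_t^{\pm1}-\id|\le C\eps q\,(Q')^{-2}.
\]
On the core, $D\tau_t$ is the rotation by the angle $\xi^{k+1}_t$. The complement of the core has relative area at most $9/q$ in $L_t\cC_{k+1}$.
\end{lemma}

\begin{proof}
The derivatives of order $j\le3$ of the Hamiltonian are $O(q^j)$, and $\eps\le q^{-3}$. Gronwall's inequality gives, for $|\xi|\le\eps$,
\[
|\phi^\xi-\id|\le C\eps q,\qquad\|D\phi^\xi-I\|\le C\eps q^2,\qquad\|D^2\phi^\xi\|\le C .
\]
Rescaling by $(Q')^{-2}$ gives the three bounds. A point of $(1-4/q)\square$ moves by at most $\eps$ under these rotations, so it stays in the region where $\zeta=1$.

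The margins of the squares have relative area at most $8/q$. The parallelogram has perimeter at most $4B/Q'$ and area at least $(Q')^{-2}/3$. The part not covered by squares lies within $2(Q')^{-2}$ of its boundary, and so has relative area at most $CB/Q'\le1/q$.
\end{proof}

\begin{lemma}\label{l:rot}
If $X\in SL_2(\R)$, $|v|=1$ and $0<\eps\le1$, then
\[
\frac1\eps\int_0^\eps\log|X\,\mathrm{Rot}_\xi v|\,d\xi\ge\log\|X\|-\log\frac1\eps-3 .
\]
\end{lemma}

\begin{proof}
Projecting on the direction most expanded by $X$, we find $\xi_0$ such that
\[
|X\,\mathrm{Rot}_\xi v|\ge\|X\|\,|\sin(\xi-\xi_0)|\ge\tfrac2\pi\|X\|\operatorname{dist}(\xi,\xi_0+\pi\Z).
\]
The average of the logarithm of this distance over an interval of length $\eps$ is at least $\log(\eps/2)-1$.
\end{proof}

\section{Proof of Theorem \ref{t1}}\label{s:t1}

\subsection{The price of one scale}
The next proposition, proved in Section \ref{s:price}, says that the growth rate passes from one scale to the next with a small loss.

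\begin{proposition}\label{p:price}
Whatever the environment up to scale $k$, the angles of scale $k+1$ can be chosen so that
\[
a_{k+1}\ge a_k-C\Bigl(\delta(q_k)+\frac{\log q_k}{q_k}\Bigr).
\]
\end{proposition}

By subadditivity, the average of $\ell^{-1}\log\|D\Phi^\ell\|$ over the disk is, for every $\ell$, at least the average positive exponent of $\Phi$. The two disks used at the first scale fill a proportion of $\cC_1$ that is bounded below. Hence $a_1\ge2a$ for some $a>0$ that does not depend on $Q_1$.

Since $q_{k+1}\ge e^{q_k}$, the condition $q_1\ge T_{n}$ implies $q_k\ge T_{n+k-1}$ for all $k$. As $\delta$ is non-increasing and $\Sigma(\omega)<\infty$, the losses in Proposition \ref{p:price} add up to less than $a$ when $Q_1$ is large. We fix such a $Q_1$, and an environment in which
\begin{equation}\label{ak}
a_k\ge a\qquad\text{for all }k.
\end{equation}

\subsection{The limit map}
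\begin{proof}[Proof of Theorem \ref{t1}, item (1)]
The map $h_{k+1}$ preserves each $(k+1)$-cell. Thus
\[
|H_{k+1}-H_k|\le2B_k/Q_{k+1},\qquad|H_{k+1}^{-1}-H_k^{-1}|\le2/Q_{k+1}.
\]
By Proposition \ref{p:reg}, both bounds are summable. So $H_k$ converges uniformly to an area-preserving homeomorphism $H$, and $H_k^{-1}$ converges uniformly to $H^{-1}$.

By \eqref{alpha}, $\alpha_k$ converges to some $\alpha$ with $|\alpha-\alpha_k|\le4/Q_{k+1}$. The first $q_k$ multiples of $\alpha$ are then $(1/Q_k+4q_k/Q_{k+1})$-dense, for every $k$. Hence $R_\alpha$ is minimal.

The maps $f_k$ converge uniformly to $f:=H\circ R_\alpha\circ H^{-1}$. By item (3) of Proposition \ref{p:reg} and $\sum1/q_k<\infty$, the derivatives $Df_k$ converge uniformly, to a function with modulus of continuity $C'\omega$ for some $C'$. So $f$ is a $C^1$ homeomorphism with $\det Df=1$. It is therefore an area-preserving diffeomorphism of class $C^{1,\omega}$.
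\end{proof}

\subsection{The exponent}
\begin{proof}[Proof of Theorem \ref{t1}, item (2)]
By item (1), area is ergodic for $f$. Its exponents are thus almost everywhere equal to $\pm\lambda$, where
\[
\lambda=\inf_{m\ge1}\frac1m\int\log\|Df^m\| .
\]
Fix $m$, let $k$ be large, and write $\varphi_n:=\log\|Df_k^n\|\ge0$. For $u\in\cC_k$ and $w=H_k(u)$,
\[
Df_k^{\ell}(w)=DH_k(c_\ell+u)\,DH_k(u)^{-1}.
\]
Since $f_k^{2\ell}=\id$, the matrix $Df_k^\ell(f_k^\ell w)$ is the inverse of this one. By \eqref{folds},
\[
\varphi_\ell(w)=\varphi_\ell(f_k^\ell w)\ge\log\|D\Gamma_\ell(u)\|-2\log q .
\]
Now cut $[0,\ell)$ into intervals of length $m$ and two shorter end pieces, and average over the $m$ possible offsets. Subadditivity gives
\[
\varphi_\ell\le\frac1m\sum_{s=0}^{\ell-1}\varphi_m\circ f_k^s+2m\log(2K).
\]
Apply this at $w$ and at $f_k^\ell w$, add, and average over $u$. The sets $f_k^s(H_k\cC_k)$, $0\le s<q$, tile the torus, so
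\[
2\ell a_k-4\log q\le\frac qm\int\varphi_m+4m\log(2K).
\]
Divide by $q$ and let $k\to\infty$. By \eqref{ak} and the $C^1$ convergence of $f_k$, we obtain $\frac1m\int\log\|Df^m\|\ge a$. Hence $\lambda\ge a>0$.
\end{proof}

\subsection{Proof of Proposition \ref{p:price}}\label{s:price}
Let the angles $\xi_i:=\xi^{k+1}_{t_i}$ be independent and uniform on $[0,\eps]$. Let $u$ be uniform on $\cC_{k+1}$ and independent of them. By definition,
\[
\Gamma'_{\ell'}=L_{t_p}^{-1}\circ\tau_{t_p}\circ M_{p-1}\circ\tau_{t_{p-1}}\circ\dots\circ M_1\circ\tau_{t_1}\circ L_{t_1}.
\]
The matrices $M_i$ depend neither on $u$ nor on these angles. Fix a unit vector $v_1$ and define
\[
w_i:=L_{t_i}\Gamma'_{t_i-1}(u),\qquad v_{i+1}:=M_i\,D\tau_{t_i}(w_i)\,v_i .
\]
The pair $(w_i,v_i)$ is a function of $(u,\xi_1,\dots,\xi_{i-1})$, so it is independent of $\xi_i$. As the twists preserve area, $w_i$ is uniform on $L_{t_i}\cC_{k+1}$.

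If $w_i$ is in the core of $\tau_{t_i}$, then by Lemmas \ref{l:twist} and \ref{l:rot} the conditional expectation of $\log(|v_{i+1}|/|v_i|)$ given $(w_i,v_i)$ is at least $\log\|M_i\|-\log(1/\eps)-3$. Otherwise, which happens with probability at most $9/q$, we have $\log(|v_{i+1}|/|v_i|)\ge-\log\|M_i\|-\log2$. Since $\log\|M_i\|\le2\log B\le Cq$, it follows that
\[
E\Bigl[\log\frac{|v_{i+1}|}{|v_i|}\Bigr]\ge\log\|M_i\|-\log\frac1\eps-C .
\]
Moreover $\|D\Gamma'_{\ell'}(u)\|\ge|v_p|/(2B^2)$. Summing over $i$ and using Lemma \ref{l:begin}, we get
\[
E[\ell'a_{k+1}]\ge\frac{q'}q\Bigl(\ell a_k-C\log q-4\log\frac1\eps\Bigr).
\]
Finally, $q\le4\log Q'\le Cq$, so
\[
\log\frac1\eps=3\log q+4\log Q'\cdot\delta(4\log Q')\le3\log q+Cq\,\delta(q).
\]
Dividing by $\ell'=\ell q'/q$ gives the required bound for $E[a_{k+1}]$. Some choice of the angles does at least as well as this mean. \qed

\section{Proof of Theorem \ref{t2}}\label{s:t2}

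Let $f$ be a $C^{1,\omega}$ diffeomorphism of a closed manifold $M$ of dimension $d$, and let $\mu$ be a hyperbolic measure. Constants now depend on $f$ and $\mu$. The idea is to find a scale at which the loss of hyperbolicity is rare compared with the H\"older exponent available there.

\subsection{Lyapunov frames}
Choose $\chi\in(0,1)$ smaller than the absolute value of every exponent. Let $E^s\oplus E^u$ be the Oseledets splitting into negative and positive exponents. For almost every $x$, define
\[
|v|_x^2:=\sum_{j\ge0}e^{2\chi j}|Df^jv|^2\ \ (v\in E^s_x),\qquad|v|_x^2:=\sum_{j\ge0}e^{2\chi j}|Df^{-j}v|^2\ \ (v\in E^u_x).
\]
Write $\R^d=\R^{d_s}\times\R^{d_u}$, normed by the maximum of the two Euclidean norms. Choose measurably linear maps $P_x:\R^d\to T_xM$ that send the two factors isometrically onto $(E^s_x,|\cdot|_x)$ and $(E^u_x,|\cdot|_x)$. Then $\|P_x\|\le2$.

The matrix $A_x:=P_{fx}^{-1}Df(x)P_x$ is block diagonal, with blocks $A^s_x$ and $A^u_x$. For $v\in E^s_x$ we have $|v|_x^2=|v|^2+e^{2\chi}|Dfv|_{fx}^2$, and a symmetric identity holds on $E^u$. These give
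\begin{equation}\label{hyp}
\|A^s_x\|\le e^{-\chi},\qquad\|(A^u_x)^{-1}\|\le e^{-\chi},
\end{equation}
as well as $\|A_x^{\pm1}\|\le C$. Put $\Theta(x):=\max(0,\log\|P_x^{-1}\|)$. This function is finite almost everywhere. Since $P_{fx}^{-1}=A_xP_x^{-1}Df(x)^{-1}$, there is $C_0\ge1$ such that
\begin{equation}\label{lip}
|\Theta(fx)-\Theta(x)|\le C_0 .
\end{equation}

\subsection{A good scale}
For $n\ge2$, let
\[
\delta_n:=\delta(T_n),\qquad S_n:=\frac{\log T_n}{4(d+d^2)},
\]
and
\[
\cG_n:=\Bigl\{x:\ \Theta(f^tx)\le\frac{\delta_n}2\Bigl(S_n+\frac\chi2|t|\Bigr)\text{ for all }|t|\le T_n\Bigr\}.
\]

\begin{proposition}\label{p:good}
If $\Sigma(\omega)=\infty$, then along some subsequence $\mu(\cG_n)\to1$ and $\delta_nS_n\to\infty$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{t2}]
Let $U$ be an open set with $\mu(U)>0$. Take $n$ large in the subsequence of Proposition \ref{p:good}, and write $T,S,\delta$ for $T_n,S_n,\delta_n$.

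The pairs $(x,P_x)$ lie in a compact subset of a manifold of dimension $d+d^2$. This subset can be partitioned into at most $Ce^{2(d+d^2)S}=C\sqrt T$ Borel pieces of diameter at most $e^{-2S}$. So there is a set $E\subset U\cap\cG_n$, all of whose pairs lie in one piece, with
\[
\mu(E)\ge\frac{\mu(U)}{2C\sqrt T}>\frac2T .
\]
By invariance of $\mu$, there are $x\in E$ and $1\le N\le T$ with $f^Nx\in E$.

For $0\le t\le N$, put
\[
x_t:=f^tx,\qquad\rho_t:=\exp\Bigl(-S-\frac\chi2\min(t,N-t)\Bigr).
\]
Both $x_0$ and $x_N$ are in $\cG_n$, so $e^{\Theta(x_t)}\le\rho_t^{-\delta/2}$. Also $\rho_t\ge e^{-T}$, so $\omega(\rho_t)\le\rho_t^{\delta}$.

Define the charts $\Psi_t:=\exp_{x_t}\circ P_{x_t}$ for $0\le t<N$, and $\Psi_N:=\Psi_0$. Let $F_t:=\Psi_{t+1}^{-1}\circ f\circ\Psi_t$ on the ball of radius $\rho_t$. If $t<N-1$, then $F_t(0)=0$, $DF_t(0)=A_{x_t}$, and
\[
\|DF_t-A_{x_t}\|\le Ce^{\Theta(x_{t+1})}\omega(\rho_t)\le C\rho_t^{\delta/2}\le Ce^{-\delta S/2}.
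\]
At the last step, the pair $(x_N,P_{x_N})$ has been replaced by a pair at distance at most $e^{-2S}$. This adds an error of at most $Ce^{\Theta(x_0)}e^{-2S}\le Ce^{-3S/2}$ to the bound on the derivative. It also gives
\[
|F_{N-1}(0)|\le Ce^{-3S/2}=Ce^{-S/2}\rho_0 .
\]
Since $\delta S$ is large, Lemma \ref{l:close} of Appendix \ref{a:close} applies. It yields a hyperbolic periodic point of $f$ within distance $2e^{-S}$ of $x\in U$. Letting $n\to\infty$ and shrinking $U$ around a point of the support proves \eqref{katok}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:good}]
Let $\mathcal N:=\{n:\delta_n\ge2^{-n}\}$. Then $\sum_{n\in\mathcal N}\delta_n=\infty$. For large $n\in\mathcal N$,
\[
J_n:=[\delta_nS_n/4,\ 3C_0T_n]\subset[T_{n-2},T_{n+1}].
\]
In particular $\delta_nS_n\to\infty$ along $\mathcal N$. These intervals have bounded overlap, so $\sum_{n\in\mathcal N}\mu(\Theta\in J_n)<\infty$. Consequently
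\begin{equation}\label{liminf}
\liminf_{n\in\mathcal N}\frac{\mu(\Theta\in J_n)}{\delta_n}=0 .
\end{equation}

Let $n\in\mathcal N$ be large and $x\notin\cG_n$. There is $|t|\le T_n$ such that
\[
\theta:=\Theta(f^tx)>\frac{\delta_n}2\Bigl(S_n+\frac\chi2|t|\Bigr).
\]
If $\theta>2C_0T_n$, then $\Theta(x)>C_0T_n$ by \eqref{lip}. Otherwise, again by \eqref{lip}, $\Theta(f^sx)\in J_n$ whenever $|s-t|\le\theta/(2C_0)$. There are at least $\theta/(2C_0)$ such times $s$, and they all satisfy $|s|\le C\theta/\delta_n$. So the average of $1_{\{\Theta\in J_n\}}$ over some symmetric time interval of the orbit of $x$ is at least $\delta_n/C$. The maximal ergodic inequality gives
\[
1-\mu(\cG_n)\le\mu(\Theta>C_0T_n)+C\,\frac{\mu(\Theta\in J_n)}{\delta_n}.
\]
The first term tends to $0$, and \eqref{liminf} takes care of the second.
\end{proof}

\section{Concluding remarks}

Here is a heuristic reason why the same series appears in both proofs. Consider blocks of length $q$. To act on them in a controlled way, a perturbation has to work at distance about $e^{-Cq}$. At that distance it can turn a vector by about $e^{-Cq\delta(q)}$, so a proportion about $\delta(q)$ of the growth is lost. Moreover, only $e^{O(q)}$ regions can be distinguished at that distance. Unless the growth is folded back within $e^{O(q)}$ steps, an orbit returns to one of them and closes up. The price $\delta(q)$ must therefore be paid once per level of the tower, and some growth survives exactly when the total price is finite. This is the counterpart of the summability criterion in \cite{DF}. The majority rule itself has no counterpart here; its work is done by the average in Lemma \ref{l:rot}.

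Our threshold is sharp for \eqref{katok}, and for the existence of an example as in Theorem \ref{t1}. We do not claim that it is sharp for \eqref{pesin}. Whether the entropy formula holds when $\delta(s)\to0$ and $\Sigma(\omega)=\infty$ is left open.

\appendix

\section{Computing the modulus of continuity}\label{a:mod}

We prove Proposition \ref{p:reg} by induction on $k$. On each $1$-cell, $f_1$ is a translation composed with the first twist or its inverse. Hence $\|Df_1\|\le K$ and $\|D^2f_1\|\le CQ_1\le Q_1^3$. Also $B_0=1$. Assume that item (1) holds at scale $k$, that $B_{k-1}\le Q_k^{1/10}$, and that item (3) holds at all earlier scales.

\smallskip
\noindent\emph{The conjugacy.} For $0\le t<q$, on the cell $c_t+\cC_k$ we have
\[
H_k=f_k^t\circ H_{k-1}\circ R_{-t\alpha_k}.
\]
The chain rule gives $\|Df_k^t\|\le(2K)^t$ and $\|D^2f_k^t\|\le t(2K)^{2t}Q^3$. Therefore
\[
B\le2q(2K)^{2q}Q^5\le(2K)^{3q}\le(Q')^{1/10}.
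\]
This is item (2), and it makes \eqref{sizes} and Lemma \ref{l:twist} available at scale $k$.

Put $\rho:=(Q')^{-4}$. Since $\delta(s)\to0$, we may assume that $\omega(\rho)\ge(Q')^{-1/2}$.

\smallskip
\noindent\emph{Changing the translation.} Let $\bar f:=H_k\circ R_{\alpha'}\circ H_k^{-1}$. At the point $H_k(z)$, its derivative is $DH_k(z+\alpha')DH_k(z)^{-1}$. By \eqref{alpha},
\[
\|D\bar f-Df_k\|\le2B^2/Q'\le\omega(\rho)/q,\qquad\|D^2\bar f\|\le2B^5\le Q'.
\]

\smallskip
\noindent\emph{Inserting the twists.} We have $f_{k+1}=g\circ\bar f$, where
\[
g:=H_k\circ\bigl(h_{k+1}\circ R_{\alpha'}\circ h_{k+1}^{-1}\circ R_{\alpha'}^{-1}\bigr)\circ H_k^{-1}.
\]
The map in parentheses preserves each cell $c'_t+\cC_{k+1}$, and acts on it by $\Gamma'_{|t|}\circ(\Gamma'_{|t-1|})^{-1}$. This equals $\gamma'_s$ with $s=t$ when $1\le t\le\ell'$. It equals $(\gamma'_s)^{-1}$ with $s=1-t$ when $-\ell'<t\le0$.

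If $s$ is not a beginning, then $g$ is the identity on the image of the cell under $H_k$. If it is, then on this image
\[
g=N\circ\tau_s^{\pm1}\circ N^{-1},\qquad N(w):=H_k(c'_t+L_s^{-1}w),\quad w\in L_s\cC_{k+1}.
\]
In the case $t\ge1$ we have $DN(0)=I$. In the case $t\le0$, the symmetry \eqref{even} gives $L_s=DH_k(c'_{t-1})$, so that $DN(0)=D\bar f(H_k(c'_{t-1}))$ has norm at most $3K$. In both cases $\|DN-DN(0)\|\le CB^2/Q'$ and $\|D^2N\|\le B^3$. Thus $DN$ and its inverse are bounded by $4K$. By Lemma \ref{l:twist},
\[
\|Dg-I\|\le C\eps q^2+CB^3\eps q(Q')^{-2}\le C\omega(\rho)/q,\qquad\|D^2g\|\le C(Q')^2 .
\]
Combining the last two steps, we obtain
\begin{equation}\label{step}
\|\Delta_k\|\le C\omega(\rho)/q,\qquad\|D^2f_{k+1}\|\le(Q')^3 .
\end{equation}
In particular $\|Df_{k+1}\|\le K+C\sum_j1/q_j\le2K$. This is item (1) at scale $k+1$.

\smallskip
\noindent\emph{The modulus.} Let $r:=|z-z'|$. If $r\ge\rho$, the first bound in \eqref{step} gives
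\[
\|\Delta_k(z)-\Delta_k(z')\|\le C\omega(\rho)/q\le C\omega(r)/q .
\]
If $r<\rho$, the second bound gives
\[
\|\Delta_k(z)-\Delta_k(z')\|\le2(Q')^3r\le\frac{\omega(\rho)}{q\rho}\,r\le\frac{\omega(r)}q .
\]
Here we used $\omega(\rho)/\rho\ge(Q')^{7/2}$ and the monotonicity of $\omega(r)/r$. This is item (3), and the induction is complete. \qed

\section{The closing criterion}\label{a:close}

The following is a standard form of the closing lemma.

\begin{lemma}\label{l:close}
There is $\eta=\eta(\chi)>0$ with the following property. For $t\in\Z/N\Z$, let $A_t$ be block diagonal matrices satisfying \eqref{hyp}, and let $\rho_t>0$ satisfy $|\log(\rho_{t+1}/\rho_t)|\le\chi/2$. Let $F_t$ be $C^1$ maps from the closed ball of radius $\rho_t$ to $\R^d$, with
\[
\|DF_t-A_t\|\le\eta,\qquad|F_t(0)|\le\eta\rho_{t+1}.
\]
Then there are points $v_t$ with $|v_t|\le\rho_t$ and $v_{t+1}=F_t(v_t)$. Moreover $DF_{N-1}(v_{N-1})\cdots DF_0(v_0)$ has no eigenvalue of modulus $1$.
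\end{lemma}

\begin{proof}
Give $N$-periodic sequences the norm $\max_t|v_t|/\rho_t$. Put
\[
(\mathcal Av)_{t+1}:=A_tv_t,\qquad\mathcal E(v)_{t+1}:=F_t(v_t)-A_tv_t .
\]
The stable block of $\mathcal A$ and the inverse of its unstable block have norm at most $e^{-\chi/2}$. Hence, after complexification,
\[
\|(z-\mathcal A)^{-1}\|\le(1-e^{-\chi/2})^{-1}\qquad\text{for }|z|=1 .
\]
On the unit ball, $\mathcal E$ is $e^{\chi/2}\eta$-Lipschitz, and $\|\mathcal E(0)\|\le\eta$. For small $\eta$, the map $(I-\mathcal A)^{-1}\mathcal E$ is therefore a contraction of the unit ball. Its fixed point $v$ is the required orbit.

For small $\eta$, the operator $z-\mathcal A-D\mathcal E(v)$ is also invertible whenever $|z|=1$. An eigenvalue $z^N$ of the product of the derivatives would give it a non-zero kernel.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AK} D.~V. Anosov and A.~B. Katok, New examples in smooth ergodic theory. Ergodic diffeomorphisms, \emph{Trans. Moscow Math. Soc.} 23 (1970).
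\bibitem{AB} A. Avila and J. Bochi, A formula with some applications to the theory of Lyapunov exponents, \emph{Israel J. Math.} 131 (2002).
\bibitem{ACW} A. Avila, S. Crovisier and A. Wilkinson, Diffeomorphisms with positive metric entropy, \emph{Publ. Math. IH\'ES} 124 (2016).
\bibitem{BHS} N. Berger, C. Hoffman and V. Sidoravicius, Nonuniqueness for specifications in $\ell^{2+\epsilon}$, arXiv:math/0312344.
\bibitem{Bo} J. Bochi, Genericity of zero Lyapunov exponents, \emph{Ergodic Theory Dynam. Systems} 22 (2002).
\bibitem{BCS} C. Bonatti, S. Crovisier and K. Shinohara, The $C^{1+\alpha}$ hypothesis in Pesin theory revisited, \emph{J. Mod. Dyn.} 7 (2013).
\bibitem{BMOS} C. Bonatti, S. Minkov, A. Okunev and I. Shilin, Anosov diffeomorphism with a horseshoe that attracts almost any point, arXiv:1802.03977.
\bibitem{Bou} H. Boukhecham, SRB measures for hyperbolic attractor in low regularity, arXiv:2205.15590.
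\bibitem{CCE} E. Catsigeras, M. Cerminara and H. Enrich, The Pesin entropy formula for $C^1$ diffeomorphisms with dominated splitting, \emph{Ergodic Theory Dynam. Systems} 35 (2015).
\bibitem{DF} J.~C.~A. Dias and S. Friedli, Uniqueness vs.\ non-uniqueness in complete connections with modified majority rules, arXiv:1309.7550.
\bibitem{DGT} N. Ding, S. Gan and Y. Tong, SRB measures for $C^{1+\mathrm{Dini}}$ diffeomorphisms, arXiv:2607.13530.
\bibitem{He} M. Herman, Une m\'ethode pour minorer les exposants de Lyapounov et quelques exemples montrant le caract\`ere local d'un th\'eor\`eme d'Arnold et de Moser sur le tore de dimension 2, \emph{Comment. Math. Helv.} 58 (1983).
\bibitem{K79} A. Katok, Bernoulli diffeomorphisms on surfaces, \emph{Ann. of Math.} 110 (1979).
\bibitem{K80} A. Katok, Lyapunov exponents, entropy and periodic orbits for diffeomorphisms, \emph{Publ. Math. IH\'ES} 51 (1980).
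\bibitem{Ko} Z. Kosloff, Conservative Anosov diffeomorphisms of the two torus without an absolutely continuous invariant measure, arXiv:1410.7707.
\bibitem{Ma} R. Ma\~n\'e, A proof of Pesin's formula, \emph{Ergodic Theory Dynam. Systems} 1 (1981).
\bibitem{Pe} Ya.~B. Pesin, Characteristic Lyapunov exponents and smooth ergodic theory, \emph{Russian Math. Surveys} 32 (1977).
\bibitem{Pu} C. Pugh, The $C^{1+\alpha}$ hypothesis in Pesin theory, \emph{Publ. Math. IH\'ES} 59 (1984).
\bibitem{Ru} D. Ruelle, An inequality for the entropy of differentiable maps, \emph{Bol. Soc. Brasil. Mat.} 9 (1978).
\bibitem{ST} W. Sun and X. Tian, Dominated splitting and Pesin's entropy formula, \emph{Discrete Contin. Dyn. Syst.} 32 (2012).
\bibitem{Ta} A. Tahzibi, $C^1$-generic Pesin's entropy formula, \emph{C. R. Math. Acad. Sci. Paris} 335 (2002).
\bibitem{WY} Y. Wang and J. You, Examples of discontinuity of Lyapunov exponent in smooth quasiperiodic cocycles, \emph{Duke Math. J.} 162 (2013).
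\bibitem{Yo} L.-S. Young, Lyapunov exponents for some quasi-periodic cocycles, \emph{Ergodic Theory Dynam. Systems} 17 (1997).
\end{thebibliography}

\end{document}
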